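# Equations in hyperbolic groups: NP-completeness without torsion, and solution sets in less space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a solvable system of equations and inequations of size $n$ in a torsion-free hyperbolic group has a solution of length at most $2^{\mathrm{poly}(n)}$. Hence the existential theory of every non-cyclic torsion-free hyperbolic group, including every non-abelian free group of finite rank, is NP-complete. We also show that the full set of solutions, as shortlex geodesics, is EDT0L in $\mathsf{NSPACE}(n\log n)$ for torsion-free hyperbolic groups and in $\mathsf{NSPACE}(n^2\log n)$ for all hyperbolic groups.

## 1. Introduction

Makanin [Ma] showed that solvability of equations in free groups is decidable. Rips and Sela [RS] extended this to torsion-free hyperbolic groups, and Dahmani and Guirardel [DG] to all hyperbolic groups. Compression methods, starting with Plandowski [Pl], later brought these problems into PSPACE. Solution sets are EDT0L in $\mathsf{NSPACE}(n\log n)$ for free groups [CDE] and in $\mathsf{NSPACE}(n^2\log n)$ for virtually free groups [DE]. For hyperbolic groups, Ciobanu and Elder [CE1, CE2] obtained $\mathsf{NSPACE}(n^2\log n)$ without torsion and $\mathsf{NSPACE}(n^4\log n)$ with torsion. To our knowledge these are the best bounds in the literature, even for deciding solvability.

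Solvability is conjectured to lie in NP. Plandowski and Rytter [PR] showed that for word equations this would follow from a singly exponential bound on shortest solutions. Diekert, Kharlampovich and Mohajeri Moghaddam [DKM] developed the same programme for free and torsion-free hyperbolic groups. The required bound was known for quadratic equations [LM, KMTV]. We prove it for all systems.

**Theorem 1 (Short solutions).** *Let $G$ be a non-cyclic torsion-free hyperbolic group with finite symmetric generating set $S$. There is a polynomial $p$ such that every solvable system of equations and inequations of size $n$ has a solution in which each variable has length at most $2^{p(n)}$. The existential theory of $G$, with constants, is NP-complete.*

**Theorem 2 (Solution sets).** *Let $G$ be a hyperbolic group with finite symmetric generating set $S$. The set of all solutions to a system of equations and inequations of size $n$, as tuples of shortlex geodesics, is EDT0L in $\mathsf{NSPACE}(n^2\log n)$. If $G$ is torsion-free, it is EDT0L in $\mathsf{NSPACE}(n\log n)$.*

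Exponential length cannot be avoided, as the system $X_0=s$, $X_{i+1}=X_i^2$ shows. The bounds in Theorem 2 match those of [DE] and [CDE]. We do not prove membership in NP for groups with torsion. Nor do we prove it for word equations in free monoids, because the short solutions we construct may involve cancellation.

Several ingredients have earlier sources.

- The slices of Section 4 adapt those of [RS], and the group $V$ there follows [DG]. We replace the Rips–Sela cylinders by randomly chosen ones. Cylinders that are stable for all triangles at once are known for residually finite hyperbolic groups [PSZ].
- Discrimination by large powers of Dehn twists is familiar from [KM, Se]. We need a quantitative form.
- The alternative between removable and quadratic equations comes from the Makanin–Rips machine [Ma, BF]. Our treatment of redundancy is a discrete relative of Gaboriau's independent generators [Ga], and our levels resemble the $\ell$-factorisations of [Pl].

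Section 2 fixes notation and Section 3 outlines the argument. Section 4 proves Theorem 2. Sections 5 and 6 prepare the proof of Theorem 1, which is given in Section 7.

## 2. Notation for equations and solution sets

The pair $(G,S)$ is fixed, and implied constants and polynomials may depend on it. We write $[x,y]=x^{-1}y^{-1}xy$.

A *system* is a finite set of conditions $W=1$ and $W\ne1$, where each $W$ is a word in $S$, variables and their inverses. Its *size* is the total length of these words. After adding $O(n)$ variables we may assume that the system is *triangular*: it has $O(n)$ conditions, of the forms $X_1X_2X_3=1$, $X=s$ with $s\in S\cup\{1\}$, and $X\neq 1$. A tuple of words is written $w_1\#\cdots\#w_r$.

A language is *EDT0L* if it consists of the terminal words obtained from a seed word by applying a sequence of free monoid endomorphisms accepted by a finite automaton. It is *EDT0L in* $\mathsf{NSPACE}(s(n))$ if such a specification can be printed using nondeterministic work space $O(s(n))$. We use two known results.

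**(F1)** [CDE, DE], in the form used in [CE2]. A finitely generated virtually free group has a finite generating set $Y$ and a regular set of quasigeodesic normal forms with the following property. For a system of equations of size $n$, with each variable constrained by one of finitely many fixed rational subsets, the solution set in normal forms is EDT0L in $\mathsf{NSPACE}(n^2\log n)$. For reduced words in a free group the bound is $\mathsf{NSPACE}(n\log n)$.

**(F2)** [CE1, CE2]. Fixed homomorphisms and projections to consecutive coordinates preserve being EDT0L in $\mathsf{NSPACE}(s(n))$. Further, let $\mathcal L$ be a language of tuples of $(\lambda,\mu)$-quasigeodesics in $G$, and let $w'$ denote the copy of $w$ in a disjoint alphabet. If $\{w\wr w' : w\in\mathcal L\}$ is EDT0L in $\mathsf{NSPACE}(s(n))$, then so is the language of shortlex tuples representing the same tuples of elements.

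## 3. Overview of the proof

Canonical representatives turn each triangle into a tripod with a central defect. In [RS] each defect has size $O(n)$, so the lifted system has size $O(n^2)$. With a random threshold in the construction, each defect has bounded expected size. The lifted system then has size $O(n)$, which gives Theorem 2.

For Theorem 1 we proceed as follows.

1. Lift a solution to a free group, and record it as labelled paths with $O(n)$ identifications between subpaths.
2. At level $\ell$, perform each identification except within distance $\ell$ of its ends. The parts left out become equations in polynomially many unknowns.
3. Choose polynomially many levels. Between consecutive levels, either the ratio is at most exponential, or a counting argument reduces the equations to a quadratic system with small coefficients.
4. Going up the levels, replace the given solution by a small family of solutions with integer parameters. Every word that is nontrivial on the given solution remains nontrivial somewhere on the family.
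5. Choose the parameters at random from an exponential range.

## 4. Reduction from hyperbolic to virtually free groups

Let $\pi\colon V\to G$ be an epimorphism from a finitely generated virtually free group, with $Y$ as in (F1). Let $\hat\pi\colon Y^*\to S^*$ be a homomorphism inducing $\pi$. Fix $\mathcal Q\subseteq V$ and a constant $C$. A *lift* of a triangular system $\Phi$ of size $n$ is a system over $V$ obtained as follows.

- Replace each $X_1X_2X_3=1$ by $X_i=P_ic_iP_{i+1}^{-1}$ for $i$ modulo 3. Here the $P_i$ are new variables and the constants satisfy $\pi(c_1c_2c_3)=1$.
- Replace each $X=s$ by $X=c$, where $\pi(c)=s$.
- Constrain each variable of $\Phi$ to $\mathcal Q$, and replace $X\ne1$ by $X\in\mathcal Q\setminus\ker\pi$.

The constants must have total length at most $Cn$. Every solution of a lift projects to a solution of $\Phi$.

**Proposition 3.** *One can choose $V,\pi,\mathcal Q,C$, with $V$ free if $G$ is torsion-free, so that:*

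(a) *$\mathcal Q$ and $\mathcal Q\setminus\ker\pi$ are rational, and $\hat\pi$ sends the normal forms of elements of $\mathcal Q$ to $(\lambda,\mu)$-quasigeodesics for fixed $\lambda,\mu$;*

(b) *every solution of every triangular system is the projection of a solution of one of its lifts.*

*Proof.* If $G$ is elementary, take $V=\mathcal Q=G$. Otherwise, by [Mi, NS], $G$ has a left-invariant roughly geodesic metric $d$, quasi-isometric to the word metric, whose Gromov products satisfy
$$e^{-(x|y)_v}\le e^{-(x|z)_v}+e^{-(z|y)_v}.\tag{1}$$

**1. Slices.** Fix $T\geq1$ so large that $(x|y)_v\le T$ whenever $v$ lies on a rough geodesic from $x$ to $y$. Choose $\theta$ uniformly at random in $[T,T+1]$, and put
$$C(x,y)=\{v:(x|y)_v\le\theta\},\qquad h(v)=\tfrac12\big(d(x,v)-d(y,v)\big).$$
For $u,v\in C(x,y)$ the four-point condition gives $d(u,v)=|h(u)-h(v)|+O(1)$. Thus each unit interval of heights contains $O(1)$ points of $C(x,y)$. The rough geodesic shows that gaps between heights are bounded.

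Define the *rank* of $v\in C(x,y)$ as
$$\#\{u\in C(x,y):h(u)<h(v)-\theta\}-\#\{u\in C(x,y):h(u)>h(v)+\theta\}.$$
Rank is a non-decreasing function of height, and it increases strictly when the height increases by more than $\theta$. Its level sets $S_1,\dots,S_t$, in order, are the *slices*. They have bounded diameter, consecutive ones are at bounded distance, and $x\in S_1$, $y\in S_t$.

Let $\mathcal K$ be the graph whose vertices are the nonempty subsets of $G$ of diameter at most a large constant, with edges given by proper inclusion. For $x\ne y$ let $p(x,y)$ be the path
$$\{x\},\ S_1,\ S_1\cup S_2,\ S_2,\ \dots,\ S_t,\ \{y\},$$
with repetitions omitted, and let $p(x,x)$ be trivial. These paths are simple and are quasigeodesics, uniformly in $\theta$. They are $G$-equivariant, and $p(y,x)$ is the reverse of $p(x,y)$.

**2. Stability.** Fix $x,y,z$ and put $\Delta(v)=(y|z)_x-d(x,v)$, so that $(y|z)_v\ge\Delta(v)$. Let $U$ be the set of $v$ with $\min\{(x|y)_v,(x|z)_v\}\le T+1$. Each unit interval contains $\Delta(v)$ for $O(1)$ points of $U$. By (1),
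$$|(x|y)_v-(x|z)_v|=O(e^{-\Delta(v)})\qquad(v\in U,\ \Delta(v)\ge T+2).\tag{2}$$

Call $v\in U$ *bad* in either of two cases:

- $v$ lies in just one of $C(x,y)$ and $C(x,z)$;
- $v$ lies in both, and some $u$ lying in both contributes differently to the two ranks of $v$.

For the pair $(x,y)$ we have $h(v)=d(x,v)-(x|y)_v-d(x,y)/2$, and similarly for $(x,z)$. So in the second case $|d(x,u)-d(x,v)|\le2T+2$, which leaves $O(1)$ candidates for $u$. By (2), $v$ is therefore bad with probability $O(e^{-\Delta(v)})$. Let $R_x$ be the maximum of $0$ and the values of $\Delta$ at bad points. Then $\Pr(R_x\ge r)=O(e^{-r})$, so $\mathbb E R_x=O(1)$.

In the region $\Delta>R_x+2T+2$ the two cylinders agree. The two ranks differ there by the constant $|C(x,z)|-|C(x,y)|$, because a point lying in just one cylinder contributes $-1$. Hence $p(x,y)$ and $p(x,z)$ have a common initial subpath $l_x$ reaching distance $(y|z)_x-O(1+R_x)$ from $x$. We choose $l_x$ to be trivial or to stay in the region $\Delta>0$.

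Define $l_y$ and $l_z$ in the same way. Since $(y|z)_x+(x|z)_y=d(x,y)$, we obtain
$$p(x,y)=l_x\,c_{xy}\,l_y^{-1},\qquad |c_{xy}|=O(1+R_x+R_y),\tag{3}$$
and likewise for the other two sides.

**3. The group $V$.** Let $V$ be the group of all lifts of elements of $G$ to the universal covering tree of $\mathcal K$. Its elements correspond to homotopy classes of paths from $\{1\}$ to singletons $\{g\}$, and $\pi$ records the endpoint. The action on the tree is proper, cocompact and without inversions. It is free if $G$ is torsion-free. So $V$ is virtually free, and is free in the torsion-free case.

Let $v(g)\in V$ be the class of $p(1,g)$. Then $v(g^{-1})=v(g)^{-1}$. The path $p(1,g)$ lifts to a geodesic in the tree, and the normal form of $v(g)$ stays within bounded distance of this geodesic. Since $p(1,g)$ is a uniform quasigeodesic in $\mathcal K$, the image of this normal form under $\hat\pi$ is a $(\lambda,\mu)$-quasigeodesic, for fixed large integers $\lambda,\mu$.

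Let $\mathcal Q$ consist of all elements whose normal forms have this property. The $(\lambda,\mu)$-quasigeodesics form a regular language [HR], and only finitely many of them represent 1. This proves (a).

**4. Lifting a solution.** Given a solution of $\Phi$, apply (3) to each of its triangles, using the same $\theta$ throughout. Extend each $l_x$ by at most one edge so that it ends at a singleton, and adjust the central paths accordingly. This gives equations $v(g_i)=P_ic_iP_{i+1}^{-1}$ in $V$ with $\pi(c_1c_2c_3)=1$. The expected total length of all the constants is $O(n)$, so some $\theta$ proves (b). ∎

**Proof of Theorem 2.** Enumerate the lifts of $\Phi$ one at a time, checking the constants with Dehn's algorithm. Each lift has size $O(n)$. Apply (F1) to it, project to the original variables, and apply $\hat\pi$. Running every endomorphism also on a primed copy of the alphabet produces the doubled words $w\wr w'$.

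Tag the states of each automaton with its lift, which takes $O(n\log n)$ bits, and join the automata at a new initial state. By Proposition 3, the resulting tuples are uniform quasigeodesics and represent exactly the solutions of $\Phi$. Now apply (F2). ∎

## 5. Parametric elements

From now on $G$ is torsion-free and non-cyclic. Centralisers of nontrivial elements of $G$ are cyclic and malnormal. We use the *big powers property* [Ol]: if $d_1,\dots,d_s\in G$ are nontrivial, consecutive ones do not commute, and $u\in G$, then $d_1^{n_1}\cdots d_s^{n_s}\ne u$ when all $|n_i|$ are large. We also need a version that counts exceptions.

**Lemma 4.** *There is a constant $C$ with the following property. Let $y\neq1$, let $u_0,\dots,u_s\in G$ with $s\ge1$, and suppose that $u_1,\dots,u_{s-1}$ do not commute with $y$. For nonzero integers $e_i$, the element $W=u_0y^{e_1m}u_1\cdots y^{e_sm}u_s$ is trivial for at most $Cs$ integers $m$.*

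*Proof.* We may assume that $y$ generates its centraliser. Let $A$ be the union of the geodesics joining the two fixed points of $y$ at infinity. Its stabiliser is $\langle y\rangle$. Let $\|y\|$ be the stable translation length.

We use standard facts about axes (see [De, BBF]). The number $\|y\|$ is bounded below by a positive constant. Up to a uniform additive error, $y^j$ translates $A$ by $j\|y\|$. For a translate $B$ of $A$, let $d_B(X,X')$ be the diameter of the projection of $X\cup X'$ to $B$. There is $\eta=O(\|y\|)$ such that points and other translates project to $B$ with diameter at most $\eta$, and
$$\min\{d_B(1,B'),\,d_{B'}(1,B)\}\le\eta\quad\text{for distinct translates }B,B'.\tag{4}$$

Put $A_i=u_0y^{e_1m}\cdots u_{i-1}A$ for $1\le i\le s$, and put $A_0=\{1\}$, $A_{s+1}=\{W\}$. Then
$$d_{A_i}(A_{i-1},A_{i+1})\ge\big|e_im\|y\|+\kappa_i\big|-O(\eta),$$
where $\kappa_i$ is independent of $m$. So, apart from $O(s)$ values of $m$, all these quantities exceed $3\eta$.

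For such $m$, the inequality $d_{A_i}(1,A_{i-1})\le\eta$ implies $d_{A_i}(1,A_{i+1})>2\eta$. If $i<s$, then (4) gives $d_{A_{i+1}}(1,A_i)\le\eta$. By induction $d_{A_s}(1,W)>2\eta$, so $W\neq1$. ∎

A *program* is a list $y_1,\dots,y_s$, where $y_i$ is a word in $S$ and $t_1^{\pm1},\dots,t_{i-1}^{\pm1}$. It defines functions $t_i\colon\mathbb Z^s\to G$ by
$$t_i(\mathbf m)=y_i(\mathbf m)^{m_i}.$$
The group of functions generated by $G$ and the $t_i$ is a *parametric group*. Appending an entry $d$ embeds this group in a larger one. We then call $t=d^m$ a *new power*.

**Lemma 5.** *Suppose that $W$ and all the $y_i$ have length at most $K$, and that $W$ is not identically 1. For $\mathbf m$ uniform in $\{1,\dots,M\}^s$,*
$$\Pr\big(W(\mathbf m)=1\big)\le Cs(4^sK)^s/M.$$

*Proof.* Let $\epsilon_s(K)$ be the supremum of these probabilities, so that $\epsilon_0=0$. If $y_s$ is identically 1, delete $t_s$. Otherwise write $W=u_0t_s^{e_1}u_1\cdots t_s^{e_j}u_j$. Whenever an inner $u_i$ commutes identically with $y_s$, move it past a power of $t_s$, merge the adjacent powers and delete zero powers. This does not increase the length.

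If no $t_s$ remains, the probability is at most $\epsilon_{s-1}(K)$. Otherwise $y_s$ and the inner commutators $[u_i,y_s]$ are at most $K$ nontrivial functions of the earlier parameters, each of length at most $4K$. Where none of them equals 1, Lemma 4 applies to $m_s$. Hence
$$\epsilon_s(K)\le K\epsilon_{s-1}(4K)+CK/M,$$
and the bound follows by induction. ∎

A tuple $\mathbf u$ *dominates* a tuple $\mathbf v$ *over* $L$ if $W(\mathbf u)=1$ implies $W(\mathbf v)=1$ for every word $W$ with coefficients in $L$. The default is $L=G$. Domination is transitive.

**Lemma 6.** *Let $L$ be a parametric group, let $1\ne d\in L$, and let $t=d^m$ be a new power.*

(a) *Finitely many nontrivial elements of $L$ are simultaneously nontrivial at some point. Hence $L$ is torsion-free, and centralisers of its nontrivial elements are abelian and malnormal.*

(b) *A word in $L$ and $t^{\pm1}$ that involves $t$ is nontrivial unless it contains a pinch, that is, a subword $t^{\pm1}ut^{\mp1}$ with $u\in C_L(d)$.*

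(c) *The element $t$ dominates every element of $C_L(d)$ over $L$.*

(d) *If $a,b\in S$ do not commute and $u=a^mb^{m'}a^m$ with new parameters $m,m'$, then $\langle L,u\rangle=L*\langle u\rangle$.*

*Proof.* Part (a) follows from Lemma 5 with $M$ large.

For (b), merge powers separated by elements of $C_L(d)$. Only exponents of equal sign are merged. Then apply (a) and Lemma 4.

For (c), a trivial word can be reduced by removing pinches until $t$ disappears. Each removal remains valid when $t$ is replaced by an element of the abelian group $C_L(d)$.

For (d), apply (b) to $b^{m'}$. A pinch in a reduced word would give $1\ne g\in L$ such that $a^{\pm m}ga^{\mp m}$ commutes with $b$ identically. Taking $m=0$ and $m=1$ contradicts malnormality. ∎

We call the element $u$ in (d) a *new free element*. It dominates every element over $L$.

A construction has *cost* $(s,K)$ if it appends at most $s$ entries to the program, and each new entry and each output is a word of length at most $K$ in $S$, the inputs and the new letters $t_i$. Under composition the first coordinates add and the second multiply. A construction is *cheap* if its cost is $(\mathrm{poly}(n),2^{\mathrm{poly}(n)})$. A composition of polynomially many cheap constructions is therefore cheap. None of our constructions needs to be effective.

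## 6. Quadratic systems

**Proposition 7.** *Let $P$ be a free group with a finite basis. Let $Q$ be a system over $P$ of total length at most $K$, with at most $q$ equations and at most $q$ variables, each variable occurring exactly twice. Let $\varphi$ be a solution in $P$, and let $\tau\colon P\to L$ be a homomorphism to a parametric group. Then, from the images of the basis, one can construct at cost $(\mathrm{poly}(q),(2K)^{\mathrm{poly}(q)})$ a solution of $\tau(Q)$ that dominates $\tau\varphi$ over $L$.*

We use the following theorem of [MSTW]. Given two systems of $j$ and $j'$ pairwise disjoint simple curves and proper arcs on a compact surface, orientable or not, some homeomorphism fixing the boundary pointwise moves the second system so that it crosses the first $O((j+j')^4)$ times.

*Proof.* **1. A short representative.** Discard equations without variables. Regard each other equation as a polygon, inserting an empty coefficient between adjacent variables, and glue along the variables. We treat the components of the resulting surface one after another, so assume that it is a connected surface $\Sigma$.

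The variables are disjoint proper arcs cutting $\Sigma$ into discs. Solutions are homomorphisms from its fundamental groupoid with prescribed boundary values. Homeomorphisms fixing $\partial\Sigma$ therefore act on solutions.

Represent $\varphi$ by a map to a rose which spells the coefficients along $\partial\Sigma$ and is transverse to the midpoints of the petals. The preimages of the midpoints are at most $K$ arcs and some circles. They are co-oriented and labelled, and the value of a path is read from its crossings with them.

Discard circles bounding discs. The other circles form $O(q)$ parallel families. Replace each family by one circle labelled with a new letter. This gives a solution that specialises to $\varphi$. By [MSTW], it equals $\beta\circ f$, where $f$ is a homeomorphism fixing $\partial\Sigma$ and the values of $\beta$ have length $\mathrm{poly}(K,q)$.

Apply $\tau$ and send the new letters to new free elements. Then $\beta$ becomes a solution $\rho_0$ in a parametric group $L_1$, and $\rho_0\circ f$ dominates $\tau\varphi$ over $L$. It remains to dominate $\rho_0\circ f$ over $L_1$.

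**2. Standard generators.** Choose an interior base point, which we may assume is fixed by $f$, and let $\Pi$ be the fundamental group at this point. The usual cut-and-paste classification of surfaces changes the variables, by substitutions of length $K2^{\mathrm{poly}(q)}$ in both directions, so that the system becomes
$$\prod_i[x_i,y_i]\ \prod_i w_i^2\ \prod_j z_j^{-1}c_jz_j=1.$$
There are at most two variables $w_i$. The path $z_j$ joins the $j$-th boundary component to the base point, and $c_j\in L_1$ is the value of that component.

The original variables are products of coefficients and paths $z_igz_j^{-1}$ with $g\in\Pi$. In particular, they are unaffected by conjugating at the base point.

Cap with discs the boundary components having $c_j=1$, and call the result $\hat\Sigma$. The corresponding $z_j$ are unconstrained. Cutting $\hat\Sigma$ along the curves $x_i$ and $w_i$ leaves a sphere with $r$ holes. The relation becomes $A_1\cdots A_r=1$, where each *hole* $A_i$ is a conjugate of some $c_j^{\pm1}$, $x_j^{\pm1}$ or $w_j^{\pm2}$.

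A *generic twist* about a two-sided simple closed curve with value $d\neq1$ is the $m$-th power of the Dehn twist, with $m$ a new parameter. It inserts a conjugate of $d^{\pm m}$ at each crossing. Setting $m=0$ recovers the previous solution, so nontrivial elements stay nontrivial.

**3. Degenerate cases.** Suppose first that $\rho_0(\Pi)$ is abelian. If it is trivial, then $\rho_0\circ f=\rho_0$. Otherwise let $d$ be a nontrivial value of one of the generators of $\Pi$.

The values of $\rho_0\circ f$ on the standard generators differ from those of $\rho_0$ by right factors in $C_{L_1}(d)$. The product of the $w_i$ is unchanged, because this group is torsion-free abelian. Multiply each $x_i,y_i,z_j$ on the right by its own new power of $d$. If there are two $w_i$, multiply them by a further new power and its inverse. The result is a solution, and it dominates $\rho_0\circ f$ by Lemma 6(c).

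Now let $\rho_0(\Pi)$ be non-abelian. By Lemma 6(a), $r\ge3$. Suppose that $r=3$ and there is no handle. Then $\hat\Sigma$ is a pair of pants, a projective plane with two holes, or a Klein bottle with one hole. In each case the mapping class group has a finite-index subgroup generated by twists about fixed disjoint curves [St, Sz].

So on $\hat\Sigma$ the class $f$ is a product $f_0f_1$, where $f_0$ comes from a fixed finite set and $f_1$ is a product of powers of these twists. Take $\rho_0\circ f_0$, twist generically about those of the curves that have nontrivial value, and give the unconstrained $z_j$ new free values. This dominates $\rho_0\circ f$ on the original variables.

In the remaining cases we construct a solution that dominates *every* solution in $L_1$.

**4. Embedding the pants groups.** Attach to each hole an abelian group $Z_i$ containing $A_i$:

- for a boundary hole, the corresponding conjugate of $C_{L_1}(c_j)$;
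- for a crosscap, the corresponding conjugate of $\langle w_j\rangle$;
- for a side of a handle, $\langle A_i\rangle$.

*The case $r=3$ with a handle.* The relation is $[x,y]A_3=1$, and $[x,y]\neq1$. The *pants group* is the free product $\langle x\rangle*Z_3$. Replace $x$ by $tx$, where $t=y^m$ is a new power. This preserves $[x,y]$. By malnormality, neither $[x,y]$ nor $x[x,y]x^{-1}$ commutes with $y$. So no nontrivial element of $Z_3$ or $xZ_3x^{-1}$ does. By Lemma 6(b), the pants group now embeds.

*The case $r\ge4$.* We first make all holes nontrivial. If $x_i=1$, replace it by $y_i$, after giving $y_i$ a nontrivial value if necessary. If $w_i=1$ and the preceding hole $A$ is nontrivial, change generators using
$$Aw_i^2=(Aw_i)^2\,(w_i^{-1}A^{-1}w_i).$$
This replaces the crosscap curve by $Aw_i$. Repeating this removes all trivial holes. The holes do not all commute, since otherwise the image of $\Pi$ would be abelian by Lemma 6(a).

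*Claim.* Divide the cyclic sequence of holes into three nonempty blocks, with products $U_1,U_2,U_3$. After at most four generic twists, no two of the $U_i$ commute.

The moves $AB=(ABA^{-1})A$ and $BA=A(A^{-1}BA)$ bring any chosen hole, unchanged, to either end of its block. They preserve the product of the block, and they are changes of generators that can be undone afterwards. We also use that commutation is an equivalence relation on nontrivial elements.

Suppose that $U_i=1$. Choose non-commuting holes $A$ inside this block and $B$ outside it. Bring $A$ to the end of the block and $B$ to the start of its complement. Twist about the curve enclosing these two holes, with $t=(AB)^m$. Then $U_i=U'A$ becomes $U't^{-1}At$, which is nontrivial by Lemma 6(b). So after at most three twists all the $U_i$ are nontrivial.

Next choose non-commuting holes in different blocks. After cyclic relabelling these are $A$ in the first block and $B$ in the second. The same twist changes $U_1=U'A$ to $U't^{-1}At$ and fixes $U_3$. If these commuted, then setting $m=0$ would show that $A^{-1}t^{-1}At$ commutes with $U_3$. That is,
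$$A^{-1}t^{-1}At\,U_3\,t^{-1}A^{-1}tA\,U_3^{-1}=1.$$
If $U_3$ does not commute with $AB$, this word has no pinch. If it does, the word reduces to $A^{-1}t^{-1}(AU_3A^{-1})tAU_3^{-1}$, which has no pinch by malnormality. Both contradict Lemma 6(b). Since $U_1U_2U_3=1$, the claim follows.

Put $p_j=A_1\cdots A_j$. The curves $p_2,\dots,p_{r-2}$ cut the holed sphere into pairs of pants. Define the *pants groups* to be the abstract free products
$$H_1=Z_1*Z_2,\qquad H_j=\langle p_j\rangle*Z_{j+1}\ \ (1<j<r-2),\qquad H_{r-2}=Z_{r-1}*Z_r.$$

For $j\le r-3$ let $d=A_{j+1}A_{j+2}$. By the claim, we can arrange that $d$ commutes with neither $p_j$ nor $A_{j+1}$. A generic twist about $d$ fixes the first factor of $H_j$ and conjugates the second by $d^m$. So $H_j$ embeds, by Lemma 6(b). The group $H_{r-2}$ is symmetric to $H_1$. After $O(r)$ twists all the pants groups embed.

**5. Embedding the whole group.** Form a graph of groups whose vertex groups are $L_1$ and the pants groups. It has:

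- an edge with cyclic group for each cutting curve $p_j$ or $x_i$;
- an edge with group $C_{L_1}(c_j)$ for each boundary component of $\hat\Sigma$;
- an edge with trivial group for each capped boundary component.

Let $\Gamma$ be its fundamental group, based at $L_1$. The original variables are elements of $\Gamma$, and every solution defines a homomorphism from $\Gamma$ fixing $L_1$. It suffices to make this homomorphism injective.

Twist generically about the curves of all edges with nontrivial group, using distinct parameters. Consider a nontrivial reduced loop using only such edges. If it uses no edge, its value is nontrivial because the vertex groups embed. Otherwise its value has the form
$$d_1^{\pm m_{i_1}}\cdots d_s^{\pm m_{i_s}}u,$$
where the $d_j$ are conjugates of values of the twisting curves, and neither they nor $u$ involve the new parameters.

The edge groups in each pants group form a malnormal family. Hence consecutive $d_j$ separated by a pants vertex do not commute. Consecutive $d_j$ separated by the vertex $L_1$ may commute, but then they belong to different boundary components, because the loop is reduced and the edge groups there are full centralisers. In that case their parameters are different.

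By Lemma 6(a), specialise the old parameters so that these non-commutations persist and all $d_j$ stay nontrivial. Each commuting pair merges into a power of one element of $G$, whose exponent is a nonzero linear form in the new parameters. Choose the new parameters so that all exponents are large. The big powers property shows that the loop has nontrivial value.

Finally, give the $z_j$ of the capped components new free values. By Lemma 6(d), all nontrivial reduced loops now have nontrivial value, so $\Gamma$ embeds.

We have used $O(q)$ twists and free elements and $\mathrm{poly}(q)$ changes of generators. After Step 2, each of these multiplies lengths by at most $\mathrm{poly}(q)$. This gives the stated cost. ∎

## 7. Reduction from arbitrary to quadratic systems

**Proposition 8.** *Let $\Phi$ be a solvable triangular system of size $n$. There is a cheap construction, with no inputs, of a solution of $\Phi$ in a parametric group.*

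*Proof.* **1. Paths and bands.** By Proposition 3, some lift of $\Phi$ is solvable in the free group $V$. Triangulate this lift. For reduced words, $uvw=1$ holds exactly when $u=PQ$, $v=Q^{-1}R$ and $w=R^{-1}P^{-1}$ letter for letter, for some words $P,Q,R$. We thus obtain a solvable system of $O(n)$ word equations with involution, of the forms $X=X'X''$ and $X=a$ with $|a|\le1$. Its regular constraints say that all values are reduced and that the constraints of the lift hold.

Diekert, Gutiérrez and Hagenah [DGH] show that a solvable word equation with involution, of length $d$ and with constraints given by automata with $N$ states in total, has a solution with exponent of periodicity $2^{O(d+N\log N)}$. Systems reduce to single equations. So we may fix a solution in which no value contains a factor $u^E$ with $u$ nonempty, where $E=2^{\mathrm{poly}(n)}$. It projects to a solution of $\Phi$, inequations included.

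Replace each basis letter $a$ by two letters $a'a''$, evaluated in $G$ as $\pi(a)$ and $1$. All values now have even length, and they still contain no $E$-th power.

Draw the value of each variable as a labelled path, with the paths disjoint. Paths coming from equations $X=a$ are *constant*, and have length at most 2. Each equation $X=X'X''$ gives two *bands*: label-preserving isometries from the paths of $X'$ and $X''$ onto a prefix and a suffix of the path of $X$. We omit empty bands. The *width* $w$ of a band is the length of its domain, and is even.

An *end* $\varepsilon$ is a band together with an orientation of its domain. We write $\alpha_\varepsilon[s,t]$ for the part of the domain between distances $s$ and $t$ from its initial point, and $\beta_\varepsilon[s,t]$ for the image of that part.

**2. Redundant links.** For $0\le d<w/2$, the *link* $(\varepsilon,d)$, of *depth* $d$, joins the edges $\alpha_\varepsilon[d,d+1]$ and $\beta_\varepsilon[d,d+1]$. Order the links by decreasing depth, breaking ties by a fixed order on the ends. A link is *redundant* if its two edges are already joined by a chain of earlier links. Such a chain respects orientations, since no letter equals its inverse.

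The non-redundant links form a forest on the set of edges. The two edges of a redundant link are joined by a chain of earlier non-redundant links.

If $(\varepsilon,d)$ is redundant and $d\ge1$, then so is $(\varepsilon,d-1)$. To see this, shift the chain sideways by one edge, which is possible because its links have depth at least 1. A link $(\varepsilon',d')$ becomes either $(\varepsilon',d'-1)$ or, as widths are even, a link of depth at least $d'$. In both cases the new link precedes $(\varepsilon,d-1)$.

Hence there is a number $D(\varepsilon)$ such that $(\varepsilon,d)$ is redundant exactly when $d<D(\varepsilon)$.

**3. Choice of levels.** Let $\mathcal R_0$ consist of $1$, $2$, and the positive values among the path lengths, the half-widths $w/2$ and the numbers $D(\varepsilon)$. Then $|\mathcal R_0|=O(n)$.

Call consecutive elements $a<b$ of $\mathcal R_0$ a *gap* if $b>100Ea$. For a gap put
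$$\Lambda=\lfloor b/4\rfloor,\qquad \ell^*=\lfloor\Lambda/E\rfloor,$$
and call a band *wide* if $w/2\ge b$. An *offset* is an integer $r\in[0,\ell^*]$ such that $\alpha_\varepsilon[0,\Lambda]$ and $\alpha_{\varepsilon'}[r,r+\Lambda]$ have the same label, for some ends $\varepsilon,\varepsilon'$ of wide bands.

Each ordered pair of ends gives at most one offset. Indeed, two offsets would give a word of length at least $\Lambda$ with period at most $\Lambda/E$, and hence an $E$-th power.

Let $\mathcal R$ consist of $\mathcal R_0$ together with $\ell^*$ and the positive offsets of every gap. Then $|\mathcal R|=O(n^3)$. The *levels* are the elements of $\mathcal R$ that are at least 2. Consecutive levels $k<\ell$ satisfy at least one of the following:

- *short step:* $\ell\le100Ek$;
- *long step:* $a\le k<\ell\le\ell^*$ for some gap $a<b$.

**4. The system at a level.** The *special points* are the endpoints of the paths, and the endpoints of $\alpha_\varepsilon[0,r]$ and $\beta_\varepsilon[0,r]$ for $r\in\mathcal R$ with $r\le w/2$. Their number is $q=O(n^4)$.

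At level $\ell$, a band with $w/2>\ell$ has a *core*, its restriction to $\alpha_\varepsilon[\ell,w-\ell]$. The *cut points* are the images of special points under compositions of cores and their inverses. They divide the paths into *pieces*. The domain and range of a core have special endpoints, so cores map pieces to pieces. A *segment* is an equivalence class of pieces under these maps. No piece is equivalent to its own reverse, since its label is reduced and nonempty.

*There are at most $2q$ segments.* Given an oriented piece, follow a chain of cores from its initial point to a special point, carrying the piece along. If the piece cannot be carried further, its initial point is an endpoint of the domain or range of a core, and so is already special. Thus every piece is equivalent to one that starts at a special point.

*A subpath of length $t$ contains at most*
$$2q(1+Et/\ell)\tag{5}$$
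*cut points.* Indeed, a chain of cores carries along the whole $\ell$-neighbourhood of a point, with its label. Two distinct points of a path related by an orientation-preserving chain are therefore more than $\ell/E$ apart, as otherwise an $E$-th power would appear. There are at most $q$ classes of cut points, and two orientations.

Let $P_\ell$ be the free group on the segments, with one orientation chosen for each. A subpath between cut points spells a word in $P_\ell$. A *level-$\ell$ solution* is a homomorphism $\tau$ from $P_\ell$ to a parametric group which gives the constant paths their values in $G$ and satisfies
$$\tau(\alpha_\varepsilon[0,r])=\tau(\beta_\varepsilon[0,r])\qquad\text{for all }\varepsilon\text{ and all }r\in\mathcal R\text{ with }r\le\min(\ell,w/2).\tag{6}$$
Because of the cores, (6) then holds for all $r\in\mathcal R$ with $r\le w/2$. Taking $r=w/2$ at both ends shows that the domain and range of each band have the same value. The labels define a level-$\ell$ solution $\tau_\ell^\circ$ with values in $G$.

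We shall construct, level by level, a level-$\ell$ solution $\tau_\ell$ that dominates $\tau^\circ_\ell$. Segments longer than $\ell$ occur neither in (6) nor in constant paths. So at level 2 we can give the segments of length at most 2 their values under $\tau_2^\circ$, and give the others new free values.

Now let $k<\ell$ be consecutive levels, and suppose that $\tau_k$ has been constructed, with values in $L$. Subdivision of pieces gives a homomorphism $\varphi\colon P_\ell\to P_k$ with $\tau^\circ_\ell=\tau^\circ_k\varphi$. Thus $\tau_k\varphi$ is a level-$\ell$ solution dominating $\tau_\ell^\circ$. It suffices to construct cheaply a level-$\ell$ solution that dominates $\tau_k\varphi$.

In a short step, give each segment $s$ of length at most $\ell$ the value $\tau_k\varphi(s)$, and give the others new free values. By (5) at level $k$, the words $\varphi(s)$ used here have length $O(qE^2)$. So the step is cheap.

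**5. Long steps: discarding dead ends.** Consider a long step in the gap $a<b$. Every band is wide or has $w/2\le a$. An end of a wide band is either *live*, meaning $D(\varepsilon)\le a$, or *dead*, meaning $D(\varepsilon)\ge b$.

*Claim 1.* Suppose that $\tau$ agrees with $\tau_k\varphi$ on all segments of length at most $k$, and satisfies (6) with $r=\ell$ for all live ends. Then $\tau$ is a level-$\ell$ solution.

The conditions on constant paths and the equations (6) with $r\le k$ involve only segments of length at most $k$, so they hold. It remains to treat $r=\ell$ for a dead end $\varepsilon$.

Place the value of each segment on one chosen edge of that segment, and give its other edges the value 1. This defines $\tau$ on all subpaths, and the cores preserve these values.

The link $(\varepsilon,\Lambda)$ is redundant. So its edges are joined by a chain of non-redundant links of depth at least $\Lambda$. The bands of this chain carry $\alpha_\varepsilon[0,\Lambda]$ to $\beta_\varepsilon[0,\Lambda]$, and they are wide because their half-widths exceed $a$.

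Each step of the chain passes, in one direction or the other, between $\alpha_{\varepsilon'}[r,r+\Lambda]$ and $\beta_{\varepsilon'}[r,r+\Lambda]$. Here $\varepsilon'$ is an end of a band of width $w$, and $0\le r\le w-2\Lambda$. It suffices to show that
$$\tau(\alpha_{\varepsilon'}[r,r+\ell])=\tau(\beta_{\varepsilon'}[r,r+\ell]).$$

If $r\ge\ell$, these subpaths are matched by the core. If $r<\ell$, then $r+\Lambda<b$, so the link used is $(\varepsilon',r+\Lambda)$. It is non-redundant, so $\varepsilon'$ is live. Moreover $r$ is an offset, so $r\in\mathcal R\cup\{0\}$, and therefore $r\le k$.

The two sides of $\varepsilon'$ thus have equal values on $[0,r]$ by (6), on $[0,\ell]$ by hypothesis, and on $[\ell,\ell+r]$ by the core. Hence they have equal values on $[r,r+\ell]$. This proves Claim 1.

**6. Long steps: counting.** For a set $B$ of live ends, let $\nu_B(s)$ be the total number of occurrences of $s^{\pm1}$ in the subpaths $\alpha_\varepsilon[0,\ell]$ and $\beta_\varepsilon[0,\ell]$ with $\varepsilon\in B$. Let $|s|$ be the length of the segment $s$.

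*Claim 2.* For every set $B$ of live ends,
$$\sum_{s:\ \nu_B(s)>0}|s|\,(\nu_B(s)-2)\le2|B|k.$$

The classes of edges under links of depth at least $\ell$ are exactly the edges of the segments. The non-redundant links of smaller depth form a forest on these classes, since the last link of a cycle would be redundant.

This forest contains the $|B|(\ell-k)$ links $(\varepsilon,d)$ with $\varepsilon\in B$ and $k\le d<\ell$. Their endpoints lie in segments with $\nu_B>0$. Hence
$$\sum_{\nu_B(s)>0}|s|\ge|B|(\ell-k).$$
On the other hand $\sum_s|s|\,\nu_B(s)=2|B|\ell$. Subtracting twice the inequality from this identity proves Claim 2.

**7. Long steps: solving.** Start with $B$ equal to the set of all live ends. While some segment $s$ with $|s|>k$ has $\nu_B(s)=1$, remove from $B$ the end in whose equation it occurs, and call $s$ *eliminated*. An eliminated segment occurs in no equation that remains after its removal.

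When this process stops, the only negative terms in Claim 2 come from segments of length at most $k$. So every segment with $\nu_B(s)\ge3$ has length at most $(2|B|+2q)k$.

Call $s$ *frozen* if $|s|\le k$ or $\nu_B(s)\ge3$, and give it the value $\tau_k\varphi(s)$. By (5), $\varphi(s)$ has length $2^{\mathrm{poly}(n)}$ for every frozen $s$.

For each $\varepsilon\in B$ consider the following equation over $P_k$:
$$\alpha_\varepsilon[0,\ell]\;\beta_\varepsilon[0,\ell]^{-1}=\alpha_\varepsilon[0,k]\;\beta_\varepsilon[0,k]^{-1}.\tag{7}$$
On the left we read the subpaths at level $\ell$, replacing each frozen segment $s$ by $\varphi(s)$ and treating the other segments as variables. On the right we read them at level $k$, as coefficients.

Every variable of this system occurs exactly twice. By (5), its total length is $2^{\mathrm{poly}(n)}$. The map $\varphi$ solves it, because the parts $[k,\ell]$ of the two sides are identified at level $k$ and cancel. The right-hand sides have trivial image under $\tau_k$.

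Proposition 7 therefore cheaply provides values for these variables that satisfy (6) with $r=\ell$ for every $\varepsilon\in B$, and that dominate their values under $\tau_k\varphi$ over $L$.

Give new free values to all remaining segments other than the eliminated ones. Then solve for the eliminated segments in reverse order, each from its own equation. There are $O(n)$ such equations, each of length $O(qE)$ by (5), so this is cheap.

By Claim 1, the result $\tau_\ell$ is a level-$\ell$ solution. It dominates $\tau_k\varphi$ on the segments that were not eliminated. The eliminated segments are given by the same words in the other segments for both solutions. So $\tau_\ell$ dominates $\tau_k\varphi$.

**8. Conclusion.** There are $O(n^3)$ levels, so the whole construction is cheap. At the top level there are no cores, and each path consists of at most $q$ pieces.

The values of the paths satisfy all the word equations, with constants evaluated in $G$. Hence they satisfy the equations of $\Phi$. They dominate the solution of $\Phi$ fixed in Step 1, so the inequations hold in the parametric group as well. ∎

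**Proof of Theorem 1.** Triangulate the system and apply Proposition 8. We obtain a program with $s=\mathrm{poly}(n)$ entries, in which all entries and all values of variables have length at most $K=2^{\mathrm{poly}(n)}$. The equations hold for every choice of the parameters.

By Lemma 5 and a union bound, there is $M=2^{\mathrm{poly}(n)}$ such that some $\mathbf m\in\{1,\dots,M\}^s$ also satisfies all the inequations. By induction $t_i(\mathbf m)$ has length at most $(KM)^i$. Every variable therefore has length at most $K(KM)^s=2^{\mathrm{poly}(n)}$.

For an existential sentence, guess the truth values of its atomic formulas. This reduces it to a system. By [DKM], a system of equations and inequations of size $n$ over $G$ that has a solution of length $N$ has a solution given by straight-line programs of size $\mathrm{poly}(n+\log N)$. Guess such programs, which by the above have polynomial size. They can be checked in polynomial time, because the compressed word problem of a hyperbolic group is in P [HLS].

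So the existential theory of $G$ is in NP. It is NP-hard already for quadratic equations [KMTV]. ∎
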